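# Approximately counting paths and trees: base two, small space, and a subexponential regime

Claude

*Autonomous unpublished manuscript*

## 1. Results

To *approximate* a count $Z$ is to output $\widehat Z$ with $\Pr[|\widehat Z-Z|\le\varepsilon Z]\ge1-\delta$. Our time bounds suppress a factor $\varepsilon^{-2}\log(2/\delta)$. Our space bounds suppress factors polynomial in $\log(2/\varepsilon\delta)$. The pattern has $k$ vertices, and the host has $n$ vertices and $m$ arcs. Logarithms are binary.

### Best previous bounds

- **Paths.** Panolan, Saurabh, Zehavi and Xue [1] approximate the number of directed $k$-paths in time $2^kk^{O(1)}(n+m)$. Koana [2] also obtains $2^kn^{O(1)}$. Both use space about $2^k$. In polynomial space the best bound is $4^{k+o(k)}n^{O(1)}$ [3].
- **Forests.** The best bound is $(2+\eta)^kn^{O_\eta(1)}$, in exponential space [1]. That paper asks whether time $2^kn^{O(1)}$ is possible, and whether its algorithms can be made to use polynomial space.
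- **Multilinear monomials of monotone circuits.** The best base is $3.841$ [4], or $4.075$ in polynomial space [5]. Base $2$ is known for 0–1 right-skew circuits [2].
- **Long paths.** Directed Hamiltonian cycles can be counted in time $2^{n-\Omega(\sqrt n)}$ [6]. Since the refutation of the Exponential Time Hypothesis [7], their existence can be decided in time $2^{o(n)}$ [8, 9]. Subexponential counting is known for average degree $2^{o(\sqrt{\log n})}$ (see [9]). I know of no earlier $(2-c)^n$-time approximation scheme for general digraphs.

### New results

A *circuit* has variables as inputs and binary $+$ and $\times$ gates. The two inputs of a $+$ gate must have equal degree. Positive integer coefficients can be produced by repeated doubling. For a circuit $C$ of degree $k$ with $s$ gates, let $Z(C)$ be the sum of the coefficients of its multilinear monomials.

**Theorem 1.** For every fixed $\eta>0$, $Z(C)$ can be approximated in time $2^kk^{O_\eta(1)}s^{O(1)}$ and space $(1+\eta)^ks^{O(1)}$.

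**Theorem 2.**

(a) $Z(C)$ can be approximated in time $2^{k+O(\sqrt k\log k)}s^{O(1)}$ and polynomial space.

(b) If $Z(C)>0$ can be decided for all circuits in randomized time $f(k)s^{O(1)}$, then $Z(C)$ can be approximated in time $f(k)2^{O(\sqrt k\log k)}s^{O(1)}$.

**Theorem 3.** Let $4\le k\le n\le k\,2^{\sqrt{\log k}}$. Put
$$\lambda=\log\log k,\qquad \Lambda=\log(n/k)+\lambda,\qquad \Gamma=\frac{k\sqrt{\Lambda\lambda^3}}{(\log k)^{1/4}}.$$
The number of $k$-paths in any $n$-vertex digraph can be approximated in time $2^{O(\Gamma)}$.

Thus the $2^k$ in the main theorem of [1] becomes $2^{o(k)}$ whenever $n\le k\,2^{(\log k)^{0.49}}$. For Hamiltonian paths the time is $2^{O(n(\log\log n)^2/(\log n)^{1/4})}$. The same holds for Hamiltonian cycles, by splitting a vertex into a source and a sink.

To apply Theorems 1 and 2 to a forest, root its components and set
$$P_{i,v}=x_v\prod_{j\text{ child of }i}\ \sum_{u\in N(v)}P_{j,u},\qquad P=\prod_{i\text{ root}}\sum_vP_{i,v}.$$
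For an oriented forest use in- or out-neighbours as appropriate. After zero gates are removed, this is a circuit of size $O(k(n+m))$, and $Z(C)$ is the number of embeddings. The usual dynamic program over a tree decomposition gives polynomial-size circuits for patterns of any fixed treewidth.

So Theorem 1 answers the first question of [1], and extends the answer to bounded treewidth. Theorem 2(a) answers the second question for forests, with a better running time than in [1]. For paths it answers it up to a factor $2^{O(\sqrt k\log k)}$ and the polynomial in $n$.

**What is not proved.** The polynomial factors here are not linear in $n+m$. I do not obtain a base below $2$ for all $n$; that is open even for detecting directed $k$-paths. A $2^{o(k)}n^{O(1)}$ bound for all $n$ would give a randomized FPT algorithm for Clique [10, 11]. Conversely, Theorem 2(b) and [11, Theorem 1.2] give such a bound if $\mathrm{FPT}=\mathrm W[1]$.

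**Method.** We cut a solution into blocks and hash each block separately. This reduces approximate counting to decision, with overhead exponential only in the number of blocks. The decision problems can be solved in characteristic two, where the signs of the exterior algebra disappear. The three theorems use blocks of size $\Theta(k)$, $\sqrt k$ and $(\log k)^{\Theta(1)}$, respectively.

## 2. Counting with box queries

Call a random variable $Y\ge0$ an *$M$-estimator* of $Z$ if $\mathbb EY=Z$ and $\mathbb EY^2\le MZ^2$. We use two closure properties.

- By Minkowski's inequality, a nonnegative combination of $M$-estimators is an $M$-estimator of the same combination.
- An $M'$-estimator of the random value of an $M$-estimator of $Z$ is an $MM'$-estimator of $Z$.

Our estimators call a randomized *coarse counter*, which is valid with probability at least $2/3$. We analyse *idealized* runs, in which each invalid answer is replaced by a valid one.

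This suffices. Suppose an idealized run gives an $M$-estimator in expected time at most $T$. Average $\lceil20M\varepsilon^{-2}\rceil$ runs, and abort after $T^*=20T\lceil20M\varepsilon^{-2}\rceil$ steps. By Chebyshev and Markov, the average is accurate with probability at least $0.9$. Taking medians reduces the error of each coarse call to $1/(20T^*)$, at the cost of a factor $O(\log T^*)$. The real and idealized computations then agree with probability at least $0.95$. A final median of $O(\log(2/\delta))$ averages gives confidence $1-\delta$.

Our counts are integers with polynomially many bits, so a sufficiently accurate estimate can be rounded to the exact answer. We may therefore assume that $\log(1/\varepsilon)$, and hence $\log T^*$, is polynomial in the input size.

Let $\Omega\subseteq(\mathbb F_2^L)^r$. A *box query* specifies affine subspaces $H_1,\dots,H_r\subseteq\mathbb F_2^L$ by linear equations, and asks whether $\Omega$ meets $H_1\times\dots\times H_r$.

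**Lemma 4.** Put $Q=(2L+2)^r$. Suppose box queries can be answered with bounded error in expected time $T$. Then $|\Omega|$ has a $64Q^3$-estimator whose idealized run takes expected time $Q^{O(1)}T$ and uses $(rL)^{O(1)}$ additional space.

This is a small-space version of the reduction of Dell, Lapinskas and Meeks [12]. Refining a coarse count along a prefix tree goes back to Sinclair and Jerrum [13].

*Proof.* Write $N=|\Omega|$. By repetition, assume each query errs with probability at most $1/(80Q)$.

**The coarse counter.** For $\ell\in\{0,\dots,L\}^r$, a random *$\ell$-box* imposes $\ell_i$ independent uniformly random affine equations on coordinate $i$. Points lie in $H_i$ pairwise independently, with probability $2^{-\ell_i}$. The box meets $\Omega$ with probability at most $N2^{-|\ell|}$, where $|\ell|=\sum_i\ell_i$.

Suppose $N>0$. We claim that some $\ell$ has $2^{|\ell|}\ge N/Q$ and hitting probability at least $2^{-r}$.

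Set $\Omega_r=\Omega$. Given a set $\Omega_i$ of $i$-tuples, group its prefixes of length $i-1$ by the integer part of the logarithm of their number of extensions in $\Omega_i$. One group accounts for at least $|\Omega_i|/(L+1)$ tuples. Call this group $\Omega_{i-1}$ and its value $\ell_i$. Then
$$|\Omega_i|\le(2L+2)\,2^{\ell_i}|\Omega_{i-1}|.$$
Since $|\Omega_0|=1$, we get $N\le Q2^{|\ell|}$.

Each member of $\Omega_{i-1}$ has at least $2^{\ell_i}$ extensions in $\Omega_i$. By the second moment method, $H_i$ admits one of them with probability at least $1/2$. Exposing $H_1,\dots,H_r$ in order proves the claim.

Query $8\cdot2^r$ random $\ell$-boxes for every $\ell$, which is $8Q$ queries in total. Let $X$ be the largest $2^{|\ell|}$ for which a box meets $\Omega$, or $0$ if there is none. For $N>0$,
$$\Pr[X<N/Q]\le e^{-8},\qquad \Pr[X>64QN]\le1/8.$$
Hence, allowing for query errors, $\widetilde N=QX$ satisfies
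$$N\le\widetilde N\le KN,\qquad K=64Q^2,$$
with probability at least $2/3$. This also holds when $N=0$. We call such an answer *valid*.

**Refinement.** View tuples as the leaves of the binary prefix tree of depth $rL$. Let $N(v)$ be the number of members of $\Omega$ below a node $v$. Fixing a prefix only adds linear equations, so the coarse counter gives an estimate $\widetilde N(v)$. In the analysis, regard valid estimates as drawn in advance for all nodes.

Output $0$ if the root estimate is $0$. Otherwise define
$$q(v)=\min_{u\text{ a prefix of }v}\frac{\widetilde N(u)}{\widetilde N(\text{root})},\qquad\text{so that}\qquad\frac{N(v)}{KN}\le q(v)\le\frac{KN(v)}N.$$
Search depth first from the root. From a visited node $v$, enter each child $u$ independently with probability $q(u)/q(v)$. Output $Y=\sum1/q(x)$, summed over the visited leaves $x$.

Node $v$ is visited with probability $q(v)$. Thus $\mathbb EY=N$, and the expected number of visited nodes is at most $K(rL+1)$. Two members $x,y$ of $\Omega$ with longest common prefix $v$ are both visited with probability $q(x)q(y)/q(v)$. Therefore
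$$\mathbb EY^2\le\sum_{v:N(v)>0}\frac{N(v)^2}{q(v)}\le KN\sum_vN(v)=K(rL+1)N^2\le64Q^3N^2.$$
The search stores only its current branch and a running sum. ∎

## 3. Proof of Theorem 2

We may assume $2\le k\le s$ and that every gate feeds the output. Let $P_g$ be the polynomial at gate $g$. By induction, if $g$ has height $h$ and degree $d$, the coefficients of $P_g$ sum to at most $2^{hd}$.

For a polynomial $w$, let $w(A)$ be the coefficient of $x^A=\prod_{v\in A}x_v$, and let $Z(w)=\sum_Aw(A)$.

### 3.1 Reducing the number of variables

Replace each variable by one of $k^2$ new variables, independently and uniformly. A multilinear monomial stays multilinear with probability $\rho=\prod_{j<k}(1-j/k^2)\ge1/2$, and no other monomial becomes multilinear. For the new circuit $C'$, the value $Z(C')/\rho$ is at most $2Z(C)$, so it is a $2$-estimator of $Z(C)$.

Each run begins with this step. From now on there are $k^2$ variables.

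### 3.2 Cutting the circuit

Fix an integer $b$ with $2\le b\le k$. The *level* of a gate $g$ is $\lfloor\deg g/b\rfloor$. A product gate is *critical* if its level exceeds the levels of both its inputs.

The level of a product is at least the sum of the levels of its inputs. So a noncritical product of positive level has one input of the same level and one of level $0$.

We use gate quotients, as in [14]. For a gate $g$ of positive level and a critical gate $c$ of the same level, define
$$[g:c]=\begin{cases}\mathbf 1[g=c]&\text{if $g$ is critical},\\ [h:c]+[h':c]&\text{if }g=h+h',\\ [h:c]\,P_{h'}&\text{if $g=hh'$ is noncritical and $h'$ has level }0.\end{cases}$$
Induction gives
$$P_g=\sum_c[g:c]\,P_c.\tag{1}$$
A nonzero $[g:c]$ is homogeneous of degree $\deg g-\deg c<b$. It is either an integer of at most $s+1$ bits, or is computed by a circuit of size $s^{O(1)}$.

We define two kinds of *piece*, each with *top* $g$:

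- a terminal piece $p=g$, where $g$ has level $0$, with polynomial $w_p=P_g$;
- a branching piece $p=(g,c)$, with polynomial $w_p=[g:c]\ne0$.

A *skeleton* is an ordered full binary tree with terminal pieces at its leaves and branching pieces elsewhere. The top at the root is the output gate. The tops at the children of $(g,c)$ are the two inputs of $c$, in order. Iterating (1) shows that the output polynomial is
$$\sum_{\text{skeletons}}\ \prod_{\text{nodes }i}w_{p_i},\tag{2}$$
and each product has degree $k$.

A subtree whose top has level $l\ge1$ has at most $2l-1$ internal nodes. This follows by induction, since the children's levels satisfy $l_1,l_2<l$ and $l_1+l_2\le l$. Hence a skeleton has fewer than $4k/b$ nodes, and there are $2^{O(k/b)}$ underlying tree shapes. We estimate the contribution of each shape separately.

### 3.3 From weights to tuples

Fix a shape with nodes $1,\dots,r$. For use in Section 4, allow the polynomial of piece $p$ at node $i$ to be any homogeneous $w_{i,p}$ of the same degree as $w_p$, with nonnegative integer coefficients of $s^{O(1)}$ bits. In this section $w_{i,p}=w_p$.

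An *item* at node $i$ is a triple $(p,A,e)$ such that bit $e$ of $w_{i,p}(A)$ is $1$. Items can be encoded with $L=O(k^2+\log s)$ bits.

Let $\Omega_\sigma$ consist of the tuples $(p_i,A_i,e_i)_{i\le r}$ of items in which the $p_i$ form a skeleton, the $A_i$ are pairwise disjoint, and $\sum e_i=\sigma$. Expanding the coefficients in binary gives
$$Z\Big(\sum_{\text{skeletons of this shape}}\prod_iw_{i,p_i}\Big)=\sum_\sigma2^\sigma|\Omega_\sigma|.\tag{3}$$
Only $s^{O(1)}$ values of $\sigma$ occur. We apply Lemma 4 to each $\Omega_\sigma$.

### 3.4 Answering a query

We use the characteristic-two sieve [15]. Take indeterminates $z_{i,j}$ for $i\le r$, $j\le L$. Give an item at node $i$ with code $a\in\{0,1\}^L$ the monomial $z_i^a=\prod_jz_{i,j}^{a_j}$. For a box $H_1\times\dots\times H_r$, put
$$f_{i,p}(x,t)=\sum_{\text{items }a=(p,A,e)\in H_i}z_i^a\,x^At^e,\qquad \Phi(x)=[t^\sigma]\sum_{\text{skeletons of this shape}}\prod_if_{i,p_i}(x,t).$$
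Given the values of the $f_{i,p}$ as polynomials in $t$, dynamic programming over pairs (node, top gate) computes $\Phi$ in $s^{O(1)}$ operations.

Take further indeterminates $y_{v,j}$ for $j\in[k]$. For $S\subseteq[k]$ put $x_v(S)=\sum_{j\in S}y_{v,j}$. In characteristic two, every list $v_1,\dots,v_k$ satisfies
$$\sum_{S\subseteq[k]}\prod_{a=1}^kx_{v_a}(S)=\sum_{\varphi:[k]\to[k]}2^{k-|\operatorname{im}\varphi|}\prod_ay_{v_a,\varphi(a)}=\det(y_{v_a,j})_{a,j}.$$
This determinant is nonzero exactly when the $v_a$ are distinct. Distinct tuples of items have distinct $z$-monomials. Therefore
$$\Psi=\sum_{S\subseteq[k]}\Phi(x(S))\tag{4}$$
is a nonzero polynomial in $y,z$ exactly when the box meets $\Omega_\sigma$.

The degree of $\Psi$ is at most $k+rL$. By the Schwartz–Zippel lemma, one random evaluation over a field of characteristic two with at least $3(k+rL)$ elements answers the query with error at most $1/3$.

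### 3.5 Completing the proof

Take $b=\lceil\sqrt k\rceil$. For each $S$, evaluate the $f_{i,p}$ by enumerating the $k^{O(b)}$ sets $A$ with $|A|=\deg w_p$. Compute each coefficient from evaluations of $w_p$ by inclusion–exclusion:
$$w_p(A)=\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}\,w_p\big|_{x=\mathbf 1_{A'}}.$$
A query thus takes time $2^kk^{O(b)}s^{O(1)}$ and polynomial space.

The overhead of Lemma 4 is $(k^2+\log s)^{O(\sqrt k)}$. This is $2^{O(\sqrt k\log k)}$ if $\log s\le k^2$, and $s^{o(1)}$ otherwise. This proves (a).

For (b), set every $z_{i,j}=1$, work over the integers, and keep a separate gate for each coefficient of $t$. Then $\Phi$ is zero or has a circuit of degree $k$ and size $k^{O(b)}s^{O(1)}$. It has a multilinear monomial exactly when the box meets $\Omega_\sigma$. Answer the query with the assumed algorithm. ∎

## 4. Proof of Theorem 1

We now use a constant number of blocks, so Lemma 4 has polynomial overhead. The pieces then have too many monomials to enumerate, so we first sparsify them.

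Choose $\beta\in(0,1)$ with $(2e/\beta)^{3\beta}\le\min\{2,1+\eta\}$. Put $b=\lfloor\beta k\rfloor$. If $b<2$, then $k=O_\eta(1)$ and Theorem 2(a) suffices. Otherwise put $R=(2ek/b)^b$. Then
$$R^3\le\min\{2,1+\eta\}^k,\qquad r=O_\eta(1).$$

We need a family $\mathcal U$ of sets of variables with the following property: for all disjoint $A,B$ with $|A|\le b$ and $|B|\le k$, some $U\in\mathcal U$ contains $A$ and avoids $B$. A random set of density $b/(b+k)$ does this for a given pair with probability at least $1/R$. There are at most $3^{k^2}$ pairs. So $O(k^2R)$ random sets have the property with probability at least $0.99$. Draw $\mathcal U$ once for each average in Section 2, and assume the property holds.

### 4.1 Unbiased sketches

The following is an unbiased form of the representative weight functions of [4]. In this subsection, non-multilinear monomials are discarded.

Put $Z_B(w)=\sum_{A\cap B=\varnothing}w(A)$. Let $w$ be homogeneous of degree $d\le k$. A *$\kappa$-sketch* of $w$ is a random polynomial $\tilde w$ with nonnegative integer coefficients such that $\mathbb E\tilde w=w$ and
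$$\mathbb E\,Z_B(\tilde w)^2\le\kappa\,Z_B(w)^2\qquad\text{whenever }|B|\le k-d.$$

**Sums.** By Minkowski's inequality, a sum of $\kappa$-sketches of equal degree is a $\kappa$-sketch of the sum. Independence is not needed.

**Products.** Let $\tilde w_1,\tilde w_2$ be independent $\kappa_1$- and $\kappa_2$-sketches of total degree at most $k$. We have
$$Z_B(\tilde w_1\tilde w_2)=\sum_{A\cap B=\varnothing}\tilde w_1(A)\,Z_{A\cup B}(\tilde w_2).$$
Conditioned on $\tilde w_1$, Minkowski's inequality bounds the second moment by $\kappa_2Z_B(\tilde w_1w_2)^2$. The same argument with the factors exchanged bounds the expectation of this by $\kappa_1\kappa_2Z_B(w_1w_2)^2$. So the product is a $\kappa_1\kappa_2$-sketch.

**Thinning.** Let $w$ be given explicitly, with degree at most $b$, and let $\theta\ge1$. For $A$ in its support, put
$$\mu(A)=\min_{U\in\mathcal U,\ U\supseteq A}\ \sum_{A'\subseteq U}w(A').$$
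Charging each $A$ to a minimizing $U$ gives $\sum_Aw(A)/\mu(A)\le|\mathcal U|$. The property of $\mathcal U$ gives $\mu(A)\le Z_B(w)$ whenever $A\cap B=\varnothing$ and $|B|\le k$.

Let $j(A)$ be the largest integer $j\ge0$ with $2^jw(A)\le\max\{w(A),\mu(A)/\theta\}$. For each $j$, split the sets with $j(A)=j$ into batches of $2^j$, padding the last batch with implicit dummies. Keep one uniformly random member of each batch and multiply its coefficient by $2^j$. Call the result $w'$.

Then $\mathbb Ew'=w$, and distinct coefficients of $w'$ have nonpositive covariance. Hence
$$\operatorname{Var}Z_B(w')\le\sum_{A\cap B=\varnothing}(2^{j(A)}-1)\,w(A)^2\le Z_B(w)^2/\theta.$$
So thinning a $\kappa$-sketch gives a $\kappa(1+1/\theta)$-sketch.

Since $2^{-j(A)}\le2\theta w(A)/\mu(A)$, the polynomial $w'$ has at most $2\theta|\mathcal U|+1+\log Z(w)$ terms. Each of its coefficients is at most $Z(w)$, so $Z(w')\le2^{k^2}Z(w)$.

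**Lemma 5.** Each piece has a $3$-sketch with $Rs^{O(1)}$ terms and coefficients of $s^{O(1)}$ bits. It can be sampled in time $R^3s^{O(1)}$.

*Proof.* A constant is its own sketch. Otherwise the piece has degree $d\le b$ and a circuit with $s'=s^{O(1)}$ gates. Set $\theta=s'k$.

Build one sketch for each pair $(g,I)$, where $g$ is a gate and $I\subseteq[d]$ is an interval of length $\deg g$:

- At an input, use the variable.
- At a sum gate, add the sketches of the inputs for the same $I$, then thin.
- At a product gate, split $I$ into two consecutive intervals of the inputs' degrees, multiply the corresponding sketches, then thin.

Every thinning uses fresh random bits. Sketches for disjoint intervals depend on disjoint random bits, so the product rule applies.

By induction, a gate of height $h$ and degree $d'$ gets a $(1+1/\theta)^{hd'}$-sketch whose coefficients sum to at most $2^{(k^2+1)hd'}$. As $hd'\le\theta$, the output is a $3$-sketch.

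Every thinned table has $Rs^{O(1)}$ terms. A product has $R^2s^{O(1)}$ terms, and thinning compares each of them with each member of $\mathcal U$. ∎

For every node $i$ and piece $p$, let $w_{i,p}$ be an independent sketch of $w_p$. By the sum and product rules, the left side of (3) is a $3^r$-estimator of the shape's true contribution. We estimate it using Lemma 4. There are now only $Rs^{O(1)}$ items.

### 4.2 Evaluating the sieve in batches

It remains to evaluate (4) in time $2^ks^{O(1)}$. Put $h=\lfloor2\log R\rfloor\le k$, and fix $S\setminus[h]$. Each $x_v(S)$ is then an affine function of the $h$ bits $\mathbf 1[j\in S]$, $j\le h$.

For $|A|\le b$, the product $x(S)^A$ expands into a multilinear polynomial in these bits with at most $\sum_{j\le b}\binom kj\le R$ terms. So all the $f_{i,p}$ can be expanded in time $R^2s^{O(1)}$. The fast zeta transform gives their values at all $2^h$ choices of $S\cap[h]$ in time $2^hs^{O(1)}$.

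Repeating this for the $2^{k-h}$ choices of $S\setminus[h]$ evaluates (4) in time $2^ks^{O(1)}$ and space $R^2s^{O(1)}$. The overhead of Lemma 4 is $(k^2+\log s)^{O_\eta(1)}\le k^{O_\eta(1)}s$. Together with the bound on $R^3$, this proves Theorem 1. ∎

## 5. Proof of Theorem 3

A *network* is a bipartite multigraph whose edges, called *wires*, each carry one bit. Every node has a table that accepts or rejects each assignment to its wires. The *value* of the network is the parity of the number of assignments accepted by all nodes.

**Lemma 6 ([7]).** Let a network have at most $N$ nodes, at most $N$ wires, and maximum degree at most $N^{9/10}$. Its value can be computed in expected time $2^{O(N(\log\log N)^2/\sqrt{\log N})}$.

A slightly stronger bound is stated in [10, Lemma 3.4]. Section 6 proves the version used here.

### 5.1 Short blocks

Assume $k$ is large. Put
$$b=\Big\lceil(\log k)^{1/4}\sqrt{\Lambda/\lambda^3}\Big\rceil,\qquad r=\lfloor(k-1)/b\rfloor.$$
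Then $2\le b=O(\sqrt{\log k})$, and both $k\Lambda/b$ and $kb\lambda^3/\sqrt{\log k}$ are $O(\Gamma)$.

Classify the paths $(v_0,\dots,v_{k-1})$ by the first vertex $v_0$, the suffix $(v_{rb},\dots,v_{k-1})$, and the *unordered* set of *anchors*
$$\mathcal A=\{v_0,v_b,\dots,v_{(r-1)b}\}.$$
There are at most $n^{b+1}\binom nr=2^{O(k\Lambda/b)}$ classes. We estimate each separately.

Fix a class whose suffix is a path disjoint from $\mathcal A$. Delete the arcs entering $v_0$, redirect the arcs entering $v_{rb}$ to $v_0$, and delete the suffix.

A *segment* at $a\in\mathcal A$ is a walk $(a,u_1,\dots,u_{b-1},a')$ with $a'\in\mathcal A$ and with distinct interior vertices $u_j\notin\mathcal A$. A *solution* chooses one segment at each anchor so that the interiors are pairwise disjoint and the successor map $a\mapsto a'$ is a single cycle on $\mathcal A$. Solutions are in bijection with the paths of the class.

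Encode a segment at a given anchor with $L=b\lceil\log n\rceil$ bits. Lemma 4 then has overhead $(2L+2)^{O(r)}=2^{O(k\lambda/b)}$.

A box query restricts each anchor $a$ to a list $F_a$ of at most $n^b$ segments. It remains to decide, in time $2^{O(\Gamma)}$, whether arbitrary lists contain a solution.

### 5.2 Shortening the lists

The next lemma follows the canonical-solution and container ideas of [8, 9, 10, 16]. Its linear algebra combines the standard rank bounds for disjointness and connectivity [17].

**Lemma 7.** In time $2^{O(k/\log k)}$ one can compute a collection of list systems $(F'_a)_{a\in\mathcal A}$ with $F'_a\subseteq F_a$ and $|F'_a|\le\Delta=2^{O(b\lambda)}$. If $(F_a)$ contains a solution, so does some system in the collection.

*Proof.* Put
$$h=\lceil r/\log^2k\rceil,\qquad \Delta=\lceil4(er/h)^{b+1}\rceil.$$
An *assignment* on $J\subseteq\mathcal A$ chooses a member of $F_a$ for each $a\in J$. There are at most $(1+rn^b)^h=2^{O(k/\log k)}$ assignments on at most $h$ anchors.

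Fix orders on the anchors and on the segments, and order assignments lexicographically. If a solution exists, let $X^*$ be the first one.

**Step 1: few candidates for each restriction of $X^*$.** Put $p=r(b-1)$ and $q=h(b-1)$. Over a field of characteristic two with at least $n$ elements, give each vertex a Vandermonde column of length $p$, so that any $p$ distinct columns are independent.

Fix $J$ with $|J|=h$. For an assignment $X$ on $J$, let $\pi_X:J\to\mathcal A$ be its successor map. Let $V_X$ be the $p\times q$ matrix of the columns of its interior vertices, listed with multiplicity. Define a vector $\phi(X)$ by
$$\phi(X)_{I,H,S,S'}=\det V_X[I]\cdot\mathbf 1[\pi_X(J)=H]\cdot\mathbf 1[\pi_X(S)=S'].$$
Here $I$ is a set of $q$ rows, $H$ is a set of $h$ anchors, $S\subseteq J$ and $S'\subseteq H$.

Scan the assignments on $J$ in order. Call $X$ a *candidate* if $\phi(X)$ is not in the span of the earlier vectors. The total number of candidates over all $J$ is at most
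$$\binom rh\cdot\binom pq\binom rh4^h\le\Delta^h.\tag{5}$$

We claim that $X^*|_J$ is a candidate. Let $\pi^*$ be the successor map of $X^*$, and let $H^*=\pi^*(J)$. For $a\in H^*$, let $\tau(a)$ be the first member of $J$ in the sequence $a,\pi^*(a),\dots$. Then $\tau:H^*\to J$ is a bijection. Let $W$ be the matrix of the $p-q$ interior vertices that $X^*$ uses at anchors outside $J$. Fix $j_0\in J$, and define the linear functional
$$\psi(\phi)=\sum_I\det W\big[[p]\setminus I\big]\sum_{S\subseteq J,\ j_0\in S}\phi_{I,H^*,S,\tau^{-1}(S)}.$$

If $\pi_X(J)\ne H^*$, then $\psi(\phi(X))=0$. Otherwise the sets $S$ that contribute are the unions of cycles of $\tau\circ\pi_X$ containing $j_0$. By Laplace expansion,
$$\psi(\phi(X))=\det(V_X\mid W)\cdot2^{c-1},$$
where $c$ is the number of cycles of $\tau\circ\pi_X$.

Thus $\psi(\phi(X))\neq0$ exactly when replacing $X^*|_J$ by $X$ gives a solution. By the minimality of $X^*$, the functional vanishes on all vectors earlier than $\phi(X^*|_J)$, but not on that vector. This proves the claim.

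**Step 2: the lists.** Call an assignment on $h$ anchors *rich* if it is a candidate. Call an assignment on fewer anchors *rich* if, at some one unassigned anchor, it has more than $\Delta$ rich extensions by one segment.

The empty assignment is not rich. Otherwise we could branch $\Delta+1$ ways for $h$ steps. Two branches disagree at the anchor where they separate, so we would get $(\Delta+1)^h$ distinct candidates, contradicting (5).

For every non-rich assignment $X$ on a set $J$ with $|J|<h$, output the following system. For $a\in J$, let $F'_a=\{X_a\}$. For $a\notin J$, let $F'_a$ consist of the segments at $a$ that extend $X$ to a rich assignment. All these lists have size at most $\Delta$.

Among the sets $J$ of size at most $h$ for which $X^*|_J$ is not rich, take a largest one. By Step 1, $|J|<h$. Adding any further segment of $X^*$ gives a rich assignment, so the system output for $X^*|_J$ contains $X^*$.

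Gaussian elimination and the computation of richness take time $2^{O(k/\log k)}$. ∎

### 5.3 Short lists give a small network

We use the cut-and-count method [18] and the sparse wire encoding of [10].

Let all lists have size at most $\Delta$. Note that $\Delta=k^{o(1)}$. Give each listed segment an independent uniform weight in $[2r\Delta]$. By the isolation lemma [19], if a solution exists, then with probability at least $1/2$ there is a unique solution of minimum total weight.

An *incidence* is a listed segment together with a position in $\{0,\dots,b\}$. It *points to* the vertex at that position.

Split the anchors into $g=\lceil k^{1/4}\rceil$ nearly equal groups. Separately, split all vertices into $g$ nearly equal groups. Let $I_{\alpha\beta}$ be the set of incidences whose segment starts in anchor group $\alpha$ and which point into vertex group $\beta$.

The *profile* of a choice of segments records the number $t_{\alpha\beta}$ of its incidences in each $I_{\alpha\beta}$, and its total weight in each anchor group. There are $2^{O(\sqrt k\log k)}$ profiles.

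In the profile of a solution, $\sum t_{\alpha\beta}=r(b+1)$. Its row sums are at most $(b+1)\lceil r/g\rceil$ and its column sums are at most $2\lceil n/g\rceil$, so all are at most $k^{4/5}$. We consider only profiles that meet these conditions and have $t_{\alpha\beta}\le|I_{\alpha\beta}|$.

For each such profile, build a network with a left node for every anchor group and a right node for every vertex group. Join $\alpha$ to $\beta$ by
$$\Big\lceil\log\binom{|I_{\alpha\beta}|}{t_{\alpha\beta}}\Big\rceil+t_{\alpha\beta}$$
wires. By a fixed injective code, these wires describe a $t_{\alpha\beta}$-subset of $I_{\alpha\beta}$ with a colour $0$ or $1$ on each member. All tables reject non-codewords. They also make the following checks.

- **A left node** checks that its incidences are exactly those of one segment at each of its anchors. Each segment must be monochromatic, and the segment at $v_0$ must have colour $0$. The total weight must match the profile.
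- **A right node** checks that each non-anchor in its group is pointed to at most once. Each anchor in its group must be pointed to by exactly one position-$0$ incidence and exactly one position-$b$ incidence, and these two must have the same colour.

An accepted assignment describes a choice of segments that has the given profile, has disjoint interiors, and whose successor map is a permutation. It also colours the cycles of this permutation, with the cycle of $v_0$ coloured $0$. A choice with $c$ cycles is therefore counted $2^{c-1}$ times. So the network's value is the parity of the number of solutions with the given profile.

Answer yes if some profile has value $1$. This never happens when there is no solution. If a solution is isolated, it is the only one with its profile, and we answer yes. Two repetitions give error at most $1/4$.

Since
$$\prod_{\alpha,\beta}\binom{|I_{\alpha\beta}|}{t_{\alpha\beta}}\le\binom{r(b+1)\Delta}{r(b+1)}\le(e\Delta)^{r(b+1)},$$
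the network has $O(kb\lambda)$ wires. Its maximum degree is $O(k^{4/5}\log k)\le k^{9/10}$, so its tables can be written in time $2^{O(k^{9/10})}$.

Lemma 6 with $N=\Theta(kb\lambda)$ computes the value in time $2^{O(kb\lambda^3/\sqrt{\log k})}=2^{O(\Gamma)}$. The numbers of classes, list systems and profiles, and the overhead of Lemma 4, are also $2^{O(\Gamma)}$. This proves Theorem 3. ∎

## 6. Proof of Lemma 6

The lemma is due to [7], and I claim no novelty for it. A proof is included so that Theorem 3 does not rest on an unrefereed manuscript. The truncation step resembles the non-rigidity argument of Alman and Williams [20]. Notation is local to this section, and $N$ is large.

**Labels.** Put $B=\lceil\log N\rceil$ and $K=\lfloor\log N/(100\log B)\rfloor$. Give each node an independent uniform label in $[B]^K$. The *type* of a wire is the pair of labels of its left and right ends.

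The number of wires of a given type has mean at most $N/B^{2K}$ and variance at most $2N^{19/10}$. By Chebyshev and a union bound, some type has more than $2N/B^{2K}$ wires with probability at most $2N^{-1/10}B^{6K}\le1/2$. Resample until this does not happen.

Add dummy wires until every type has exactly $w=\lfloor2N/B^{2K}\rfloor$ wires. Each dummy wire has two new, suitably labelled ends that force its bit to be $0$. The value is unchanged, and there are now $N'=wB^{2K}\le2N$ wires.

Let $\mathbb F$ be a field of characteristic two with $O(K)$ elements, containing distinct nonzero $t_1,\dots,t_K$. The space with the wires as a basis is $\mathbb F^w\otimes(\mathbb F^{[B]\times[B]})^{\otimes K}$.

**An algebraic form of the value.** Work in $\mathbb F[x_e,y_e]/(x_e^2,y_e^2)$. The left end of wire $e$ *owns* $x_e$, and the right end owns $y_e$.

Define a linear functional $\Theta$ on monomials as follows. Each node sets a wire to $1$ if the variable it owns on that wire occurs in the monomial. Then $\Theta$ is $1$ if all tables accept, and $0$ otherwise.

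For a matrix $M$ indexed by wires, put
$$\operatorname{Exp}M=\prod_{e,f}(1+M_{ef}x_ey_f)=\prod_e\Big(1+x_e\sum_fM_{ef}y_f\Big).$$
The network's value is $\Theta(\operatorname{Exp}I)$. Also $\operatorname{Exp}(M+M')=\operatorname{Exp}M\cdot\operatorname{Exp}M'$.

In characteristic two the coefficients of $\operatorname{Exp}M$ are the minors of $M$. Hence, if $M$ has rank one, $\operatorname{Exp}M=1+u(x)v(y)$ for linear forms $u,v$.

**A low-degree family of matrices.** Let $\sigma$ swap the two coordinates of $[B]\times[B]$. Put $\nu=I+\sigma$, and let $\nu_l$ act as $\nu$ on the $l$-th tensor factor. Define
$$\widehat M(t)=\prod_{l=1}^K\big(I+(t/t_l)\,\nu_l\big).$$
The $l$-th factor of $\widehat M(t_l)$ is $I+\nu=\sigma$. So $\widehat M(t_l)_{ef}\neq0$ only if the owners of $x_e$ and $y_f$ have the same $l$-th label symbol.

Let $M(t)$ be the truncation of $\widehat M(t)$ to degree $d=\lceil\sqrt{K\ln K}\rceil$ in $t$. We bound the rank of the difference.

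Use the following basis of $\mathbb F^{[B]\times[B]}$: the vectors $\mathbf e_{ac}$ with $a<c$, of weight $-1$; the vectors $\mathbf e_{aa}$, of weight $0$; and the vectors $\mathbf e_{ac}+\mathbf e_{ca}$ with $a<c$, of weight $1$. The map $\nu$ either kills a basis vector or raises its weight by $2$.

In the product basis, every discarded term therefore raises the total weight by more than $2d$. Each nonzero entry of $\widehat M(t)-M(t)$ lies in a column of weight below $-d$ or in a row of weight above $d$. The weight of a uniform basis vector is a sum of $K$ independent mean-zero variables in $[-1,1]$. By Hoeffding's inequality,
$$\operatorname{rank}\big(\widehat M(t)-M(t)\big)\le2N'e^{-d^2/(2K)}\le\rho:=2N'/\sqrt K.$$

**Interpolation.** The polynomial $F(t)=\Theta(\operatorname{Exp}M(t))$ has degree at most $dN'$, and $F(0)$ is the network's value. Put $\mu=\lfloor dN'/K\rfloor+1$. By the Chinese remainder theorem, it suffices to compute $F(t_l+\xi)$ modulo $\xi^\mu$ for each $l$.

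Write $M(t_l+\xi)=\widehat M(t_l)+D+\xi M'(\xi)$, where $D$ has rank at most $\rho$. Then
$$\operatorname{Exp}M(t_l+\xi)=\operatorname{Exp}\widehat M(t_l)\cdot\prod_{j\le\rho}\big(1+u_j(x)v_j(y)\big)\cdot\prod_e\Big(1+\xi x_e\sum_fM'_{ef}(\xi)\,y_f\Big).$$
Modulo $\xi^\mu$, the last two products expand into at most $2^\rho\sum_{j<\mu}\binom{N'}j\le2^\rho(3K)^\mu$ terms. Each term is a product of at most $2(\rho+\mu)$ linear forms.

Partition the nodes into $B$ classes by their $l$-th label symbol. Each class owns $2N'/B$ variables. Split every linear form into its $B$ parts and expand again. This multiplies the number of terms by at most $B^{2(\rho+\mu)}$.

Now each term, the factor $\operatorname{Exp}\widehat M(t_l)$, and the functional $\Theta$ all factor over the classes. So each term can be evaluated by brute force in time $2^{O(N/B)}$.

Finally, $\rho+\mu=O(N\log\log N/\sqrt{\log N})$, and $\log B$ and $\log K$ are $O(\log\log N)$. The total time is $2^{O(N(\log\log N)^2/\sqrt{\log N})}$. ∎

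## References

1. F. Panolan, S. Saurabh, M. Zehavi, J. Xue. Counting paths and trees via exterior algebra. arXiv:2609.14682.
2. T. Koana. Approximate counting of $k$-paths in $O^*(2^k)$ time. arXiv:2609.26246.
3. A. Björklund, D. Lokshtanov, S. Saurabh, M. Zehavi. Approximate counting of $k$-paths: simpler, deterministic, and in polynomial space. *ACM Trans. Algorithms*, 2021.
4. D. Lokshtanov, S. Saurabh, M. Zehavi. Efficient computation of representative weight functions with applications to parameterized counting. SODA 2021.
5. K. Pratt. Waring rank, parameterized and exact algorithms. FOCS 2019.
6. B. Li. Counting perfect matchings and Hamiltonian cycles faster. arXiv preprint, 2023.
7. OpenAI; Claude. Two manuscripts on subexponential counting for bounded-width CNF formulas, October 2026. The contraction bound is Theorem D.1 of the OpenAI manuscript, as quoted in [10].
8. T. Koana, S. Kumabe, J. Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927.
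9. After ETH: Directed Hamiltonicity in subexponential time. arXiv:2612.06420.
10. Ajaykrishnan E S, D. Lokshtanov, S. Saurabh, J. Xue. After ETH: Subexponential parameterized algorithms for undirected paths and cycles. arXiv:2612.13406.
11. T. Koana, S. Kumabe. On problems exactly as hard as FPT = W[1]. arXiv:2612.10657.
12. H. Dell, J. Lapinskas, K. Meeks. Approximately counting and sampling small witnesses using a colorful decision oracle. *SIAM J. Comput.*, 2022.
13. A. Sinclair, M. Jerrum. Approximate counting, uniform generation and rapidly mixing Markov chains. *Inform. Comput.*, 1989.
14. L. Valiant, S. Skyum, S. Berkowitz, C. Rackoff. Fast parallel computation of polynomials using few processors. *SIAM J. Comput.*, 1983.
15. I. Koutis, ICALP 2008; R. Williams, *Inform. Process. Lett.*, 2009; A. Björklund, T. Husfeldt, P. Kaski, M. Koivisto, Narrow sieves for parameterized paths and packings, *J. Comput. Syst. Sci.*, 2017.
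16. L. Chen, Y. Mao, G. Zhang. Refuting the Set Cover Conjecture via decision sparsification. arXiv:2612.05587.
17. F. Fomin, D. Lokshtanov, F. Panolan, S. Saurabh, *J. ACM*, 2016; H. Bodlaender, M. Cygan, S. Kratsch, J. Nederlof, *Inform. Comput.*, 2015.
18. M. Cygan et al. Solving connectivity problems parameterized by treewidth in single exponential time. FOCS 2011.
19. K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica*, 1987.
20. J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
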